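\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\h}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Sd}{Sd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Duality question}

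\title{Duality for Plateau's problem with arbitrary coefficients and applications to $BV$ liftings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the least area spanned by a cycle in $\R^N$, with coefficients in any abelian group, is comparable to the $1$-modulus of the family of cycles that link it. The constant depends only on $N$. This is a max-flow min-cut theorem for the non-orientable and the size-minimizing Plateau problems, in every dimension and codimension. As an application, a $BV$ map from a cube to the quotient of any separable metric space by an isometric involution has a $BV$ lifting, with an estimate that does not depend on the target.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $u$ be a line field on $\R^N$ ($N\geq2$), that is, a map into $\mathbb{RP}^{d-1}$, smooth outside a defect set of codimension two. An orientation of $u$ has to jump on every loop along which $u$ is not orientable, so its jump set spans the defects modulo $2$. On each of these loops the integral of $|\nabla u|$ is at least $\pi$. Ignat and Lamy \cite{IL} showed that the jumps can be controlled by $\int|\nabla u|$, by an average that uses the symmetries of the target. We shall see that the lower bound on loops is by itself enough for such a control, and that this holds in every codimension.

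Fix $1\leq k\leq N-1$, set $m=N-k$, and let $G$ be an abelian group. A Lipschitz chain is a finite $G$-linear combination of Lipschitz simplices in $\R^N$, and its support is the union of their images. Let $S$ be a Lipschitz $(m-1)$-cycle; when $m=1$ we require that its coefficients add up to zero. We set
\[
\Area(S)=\inf\big\{\h^m(\spt A)\colon A\text{ a Lipschitz $m$-chain},\ \partial A=S\big\}.
\]
For $G=\Z_2$ this is the non-orientable Plateau problem \cite{Fl}. In general, multiplicities are not counted, as in Reifenberg's model of soap films \cite{Re}.

We test $S$ with polyhedral $k$-chains, which will always have integer coefficients. If $c=\sum n_i\sigma_i$ with non-overlapping convex polytopes $\sigma_i$, and $\rho\colon\R^N\to[0,\infty]$ is Borel, we write $\rho(c)=\sum|n_i|\int_{\sigma_i}\rho\,d\h^k$. A polyhedral $k$-cycle $z$ disjoint from $\spt S$ has a linking number $\lk(z,S)\in G$, its intersection number with any filling of $S$. We call $\rho$ \emph{admissible} if
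\[
\rho(z)\geq1\qquad\text{whenever }\lk(z,S)\neq0,
\]
and we consider the $1$-modulus, in the sense of Fuglede \cite{Fu}, of the linking cycles:
\[
\Mod(S)=\inf\Big\{\int_{\R^N}\rho\,dx\colon\rho\text{ admissible}\Big\}.
\]
A filling meets every linking cycle, so $\Mod(S)$ is the convex relaxation of $\Area(S)$ in which the surface may be spread out. Its dual problem is to pack linking cycles. This is how lower bounds on area are proved by slicing, for instance in \cite[Section~2]{IL}.

\begin{question*}
Does $\Mod(S)$ control $\Area(S)$?
\end{question*}

For real coefficients, with mass in place of area, there is an exact duality given by calibrations \cite{Fe,BM}. It is not available modulo $2$, or when multiplicities are ignored. For $m=1$ the discrete version of the question is classical: equality holds for $G=\Z_2$ \cite{EJ}, and the loss is at most a factor $2$ in general \cite{GW}. For $k=1$ and $G=\Z_2$, region growing gives a logarithmic loss on arbitrary graphs \cite{GVY}. Some loss is unavoidable on general graphs, and also on general Riemannian manifolds, by Freedman's examples of systolic freedom modulo $2$ \cite{Fr}. The closest results in $\R^N$ are Young's theorem that cycles modulo an integer lift to integral cycles of comparable mass \cite{Yo}, and the recent comparison of integral and real fillings in \cite{NI}. Both start from a chain with coefficients in a specific group, whereas here only a density is given.

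Our main result answers the Duality question in all cases.

\begin{theorem}\label{t:main}
There is a constant $C_N$ such that, for every $1\leq m\leq N-1$, every abelian group $G$ and every Lipschitz $(m-1)$-cycle $S$ in $\R^N$ with coefficients in $G$,
\begin{equation}\label{e:main}
\Mod(S)\leq\Area(S)\leq C_N\Mod(S).
\end{equation}
\end{theorem}

\begin{remark}
The two quantities are not equal in general (see Section~\ref{s:optim}). Our proof uses a compactness argument and gives no explicit value of $C_N$. It bounds the support of the filling and not its multiplicities, so for infinite $G$ it does not replace the mass estimates of \cite{Yo,NI}.
\end{remark}

\subsection{Cuts and flows in the cubical lattice}

Consider the cubical grid with vertices $\Z^N$, and a finitely supported $k$-cochain $\omega$ on it with values in $G$. Let $\Cut(\omega)$ be the least number of faces in the support of a $k$-cochain that agrees with $\omega$ on all integral $k$-cycles of the grid. For weights $w\geq0$ on the $k$-faces and $z=\sum z(\sigma)\sigma$, we write $w(z)=\sum w(\sigma)|z(\sigma)|$.

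\begin{theorem}\label{t:lattice}
If $w(z)\geq1$ for every integral $k$-cycle $z$ of the grid with $\omega(z)\neq0$, then
\begin{equation}\label{e:lattice}
\Cut(\omega)\leq C_N\sum_\sigma w(\sigma).
\end{equation}
Moreover, there are finitely many such cycles $z_i$ and numbers $t_i\geq0$ with
\[
\sum_it_i|z_i(\sigma)|\leq1\quad\text{for every $k$-face }\sigma,\qquad\Cut(\omega)\leq2C_N\sum_it_i.
\]
\end{theorem}

Any such packing has $\sum t_i\leq\Cut(\omega)$. Thus, up to a dimensional constant, slicing always detects the least area.

\subsection{Liftings and minimal connections}

Liftings in $BV$ were constructed with the optimal constant $2$ for the circle \cite{DI} and for $\mathbb{RP}^{d-1}$ \cite{IL}. Canevari and Orlandi \cite{CO} treated all closed manifolds, with a constant that depends on the manifold. For double coverings in the plane and their relation to minimal connections, see \cite{CDS}. Theorem~\ref{t:lattice} gives an estimate in which the geometry of the target plays no role.

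Let $\Omega=(0,1)^N$. For a measurable map $u$ from $\Omega$ to a separable metric space, set
\[
|u|_{BV}=\sum_{i=1}^N\sup_{t>0}\frac1t\int_{\Omega\cap(\Omega-te_i)}\dist\big(u(x+te_i),u(x)\big)\,dx.
\]
For a compact manifold, this agrees with the intrinsic $BV$-energy of \cite{IL} up to factors depending only on $N$. If a finite group $G$ acts by isometries on a metric space $\cN$, we give $\cN/G$ the distance $\dist([n],[n'])=\min_{g\in G}\dist(n,gn')$.

\begin{theorem}\label{t:lift}
Let a finite solvable group $G$ act by isometries on a separable metric space $\cN$. For every $u\colon\Omega\to\cN/G$ with $|u|_{BV}<\infty$ there is $n\colon\Omega\to\cN$ with $[n]=u$ a.e.\ and
\[
|n|_{BV}\leq C(N,|G|)\,|u|_{BV}.
\]
\end{theorem}

The action may have fixed points, and $\cN$ need not be compact, smooth or finite-dimensional. Uniaxial nematics correspond to $G=\Z_2$ acting on the sphere, and biaxial nematics to the quaternion group acting on $\mathbb S^3$. We do not recover the sharp constant of \cite{IL}.

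In higher codimension we obtain a version of the Almgren--Browder--Lieb inequality \cite{ABL} for all targets. Let $\cN$ be a Riemannian manifold, and let $\sys_k(\cN)$ be the infimal volume of the integral $k$-cycles that are nonzero in $G=H_k(\cN;\Z)$. Let $\Gamma\subset\R^N$ be a compact $(m-1)$-dimensional polyhedron, and let $u\in C^1(\R^N\setminus\Gamma;\cN)$ be constant outside a ball. By Alexander duality there is an $(m-1)$-cycle $S_u$ in $\Gamma$, with coefficients in $G$, such that $\lk(z,S_u)=u_*[z]$ for all $k$-cycles $z$ disjoint from $\Gamma$.

\begin{corollary}\label{c:abl}
In this setting, $\displaystyle\sys_k(\cN)\Area(S_u)\leq C_N\int_{\R^N}|\nabla u|^k\,dx$.
\end{corollary}

To prove Theorem~\ref{t:main} we replace each $k$-face of a grid, when possible, by a chain with the same boundary and small $\rho$-weight, as in Gromov's filling arguments \cite{Gr}. The faces where this is impossible are called heavy. At each scale we get an approximation of $S$ supported near the heavy faces. Joining consecutive approximations costs $\int\rho$ per scale, which is too much. As in \cite{Yo}, the remedy is flatness: where the heavy faces follow a plane, the fillings of different scales can be placed on the same surface.

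The main new ingredient is a direct proof that this happens at most places and scales, for an arbitrary density. It rests on counting pairs of coplanar cells, in the spirit of the quantitative monotonicity along lines of Cheeger, Kleiner and Naor \cite{CKN}. The property that we extract is a form of the local convexity of David and Semmes \cite{DS}, but the theory of uniform rectifiability is not needed.

Section~\ref{s:optim} contains the first inequality in \eqref{e:main} and two examples. In Section~\ref{s:fill} we deduce the second inequality from two lemmas, which are proved in Section~\ref{s:flat}. Theorems~\ref{t:lattice} and~\ref{t:lift} are proved in Sections~\ref{s:lattice} and~\ref{s:lift}. Some standard operations on chains are collected in Appendix~\ref{a:chains}. Balls are closed, $a\wedge b=\min(a,b)$, and $C$ depends only on $N$ unless indicated otherwise.

\section{The lower bound and two examples}\label{s:optim}

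We first spread a weighted surface into a density. For $z=\sum n_i\sigma_i$ as above, let $\mu_z=\sum|n_i|\mathbf 1_{\sigma_i}$.

\begin{lemma}\label{l:spread}
Let $\Sigma$ be a countable union of images of Lipschitz $m$-simplices and let $w\colon\Sigma\to[0,\infty)$ be Borel. Assume that for every polyhedral $k$-cycle $z$ and a.e.\ $y\in\R^N$,
\[
\lk(z-y,S)\neq0\quad\Longrightarrow\quad\sum_{x\in\Sigma}w(x)\mu_z(x+y)\geq1.
\]
Then $\Mod(S)\leq\int_\Sigma w\,d\h^m$.
\end{lemma}

\begin{proof}
Let $\Gamma=\spt S$, let $\eta_\eps$ be the uniform probability density on $B(0,\eps)$, and set
\[
\rho_1(p)=\int_\Sigma w(x)\eta_\eps(p-x)\,d\h^m(x),\qquad
\rho_2(p)=\eps\int_0^1\!\!\int_\Gamma\eta_{t\eps}(p-x)\,d\h^{m-1}(x)\,dt.
\]
Let $\lk(z,S)\neq0$. The map $(p,x)\mapsto p-x$ has Jacobian at most $1$ on $\spt z\times\Sigma$. By the area formula and the assumption, the set of $y$ with $\lk(z-y,S)\neq0$ has $\eta_\eps$-measure at most $\rho_1(z)$.

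For any other $y$, the cycle $z-ty$ meets $\Gamma$ for some $t\in(0,1]$. The map $(p,x,t)\mapsto y=(p-x)/t$ on $\spt z\times\Gamma\times(0,1]$ has Jacobian at most $|y|t^{-N}$, so these $y$ have $\eta_\eps$-measure at most $\rho_2(z)$. Hence $\rho_1+\rho_2$ is admissible. Its integral is $\int_\Sigma w\,d\h^m+\eps\h^{m-1}(\Gamma)$, and we let $\eps\to0$.
\end{proof}

Taking $w=1$ on the support of a filling of $S$, we obtain $\Mod(S)\leq\Area(S)$.

\paragraph{Equality fails.}
Let $N=2$, $G=\Z_3$, and let $S$ be the sum of the vertices of an equilateral triangle of side $1$. A filling must connect the three vertices, so $\Area(S)=\sqrt3$. A linking cycle in general position meets the boundary of the triangle, and it does so an even number of times. Lemma~\ref{l:spread} with $w=1/2$ on this boundary gives $\Mod(S)\leq3/2$.

\paragraph{The Euclidean structure is needed.}
Take a $3$-regular graph with $n$ vertices and girth $g$, where $g$ may be arbitrarily large. Let $G$ be its group of integral $1$-chains and let $\omega$ be the identity. The constant weight $w=1/g$ satisfies the assumption of Theorem~\ref{t:lattice}, and its sum is $3n/(2g)$. However, $\Cut(\omega)\geq n/2$, because the edges outside a cut must form a forest. So \eqref{e:lattice} fails on general graphs of bounded degree.

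\section{Filling across scales. Proof of Theorem~\ref{t:main}}\label{s:fill}

A \emph{$k$-cell} is an oriented compact convex polytope of dimension $k$. It is \emph{rational} if its vertices belong to $\Q^N$. A \emph{coplanar pair} consists of two rational $k$-cells that lie in the same $k$-plane and have disjoint relative interiors. A \emph{gauge} is a function $q$ from the rational polyhedral $k$-chains to $[0,1]$ such that
\[
q(-c)=q(c),\qquad q(c+c')\leq q(c)+q(c'),\qquad q(z)=0\ \text{ if }\partial z=0.
\]
We fix the constants
\[
\kappa=2N^2,\qquad R=4\kappa,\qquad\Lambda=(12N)^N,\qquad L=4R\Lambda,\qquad\theta_0=\frac1{3(\Lambda^k+2N)}.
\]
Given a gauge $q$ and $\theta>0$, let $Z$ be the set of centres of the $k$-faces $\sigma$ of the grid $\Z^N$ with $q(\sigma)>\theta$. Define $Z'$ in the same way for the grid $\Lambda\Z^N$. We say that $(q,\theta)$ is \emph{good} if
\begin{align}
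\dist(p,Z)&\leq\kappa\Lambda&&\text{for all }p\in Z'\cap B(0,L),\label{e:G1}\\
\dist(p,Z)&\leq\kappa&&\text{for all }p\in\conv\big(Z\cap B(0,L)\big).\label{e:G2}
\end{align}
These conditions involve finitely many faces. The first of our two lemmas says that coplanar pairs detect their failure. The second says that the contribution of a coplanar pair is summable over all places and scales.

\begin{lemma}\label{l:good}
There is a finite family $\mathcal F$ of coplanar pairs, depending only on $N$ and $k$, such that every gauge $q$ satisfies
\[
\big|\{\theta\in[\theta_0,2\theta_0]\colon(q,\theta)\text{ is not good}\}\big|\leq C\sum_{(\sigma,\sigma')\in\mathcal F}q(\sigma)q(\sigma').
\]
\end{lemma}

\begin{lemma}\label{l:pairs}
Let $(\sigma,\sigma')$ be a coplanar pair, $r_0>0$ and $r_j=\Lambda^jr_0$. For every Borel $\rho\geq0$,
\[
\sum_{j\geq0}r_j^{-k}\int_{\R^N}\big(\rho(x+r_j\sigma)\wedge1\big)\big(\rho(x+r_j\sigma')\wedge1\big)\,dx\leq C(\sigma,\sigma')\int_{\R^N}\rho\,dx.
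\]
\end{lemma}

An \emph{affine chain} is a $G$-linear combination of affine, possibly degenerate, simplices. Each simplex is determined by the ordered list of its vertices. We denote by $\#T$ the number of simplices with nonzero coefficient in $T$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
It remains to prove the second inequality. Let $\rho$ be admissible and integrable, and let $\Gamma=\spt S$. For a polyhedral $k$-chain $c$, set
\[
\|c\|=1\wedge\inf\big\{\rho(c')\colon c'\text{ polyhedral},\ \partial c'=\partial c,\ \spt c'\cap\Gamma=\emptyset\big\}.
\]
Then $c\mapsto\|x+rc\|$ is a gauge for all $x\in\R^N$ and $r>0$. Moreover $\|c\|\leq\rho(c)$ if $c$ misses $\Gamma$, which is true of almost every translate of a given chain.

\medskip
\noindent{\it Step 1. Choice of the grids and of the threshold.}
Fix $r_0>0$ and a large integer $J$. For $0\leq j\leq J$, let $r_j=\Lambda^jr_0$ and let $\cG_j$ be the cubical grid with vertices $y+r_j\Z^N$, where $y$ is uniformly distributed in $[0,r_J)^N$. Set
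\[
I_j=r_j^m\sum_\sigma\rho(\sigma),\qquad
I=\sum_{j<J}r_j^m\sum_x\sum_{(\sigma,\sigma')\in\mathcal F}\big(\rho(x+r_j\sigma)\wedge1\big)\big(\rho(x+r_j\sigma')\wedge1\big).
\]
The first sum runs over the $k$-faces of $\cG_j$, and $x$ runs over the vertices of $\cG_{j+1}$. By Fubini's theorem and Lemma~\ref{l:pairs}, each of these quantities has mean at most $C\int\rho$. By Markov's inequality we may fix $y$ with the following properties:
\begin{itemize}
\item all the cells in these sums miss $\Gamma$, and every $I_j$ is finite;
\item $I+I_0+I_J\leq C\int\rho$;
\item the quantity $a(y)$ of Lemma~\ref{l:bottom} for the grid $\cG_0$ is at most $C(S)r_0$.
\end{itemize}

Call a vertex $x$ of $\cG_{j+1}$ \emph{good} if the gauge $c\mapsto\|x+r_jc\|$ and $\theta$ form a good pair. Let $b_j$ be the number of the other vertices of $\cG_{j+1}$. By Lemma~\ref{l:good} and an average over $\theta$, we may fix $\theta\in[\theta_0,2\theta_0]$ such that
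\begin{equation}\label{e:bad}
\sum_{j<J}r_j^mb_j\leq CI\leq C\int\rho.
\end{equation}
A $k$-face $\sigma$ of $\cG_j$ is \emph{heavy} if $\|\sigma\|>\theta$; this implies $\rho(\sigma)>\theta_0$. The set $Z_j$ of centres of heavy faces is a finite subset of the lattice $\mathcal L_j=y+\frac{r_j}2\Z^N$. We have
\begin{equation}\label{e:Z0}
r_0^m\,\#Z_0\leq C\int\rho,
\end{equation}
and $Z_J=\emptyset$ provided that $J$ was chosen large enough.

\medskip
\noindent{\it Step 2. A cycle at each scale.}
If $\sigma$ is a $k$-face of $\cG_j$ that is not heavy, choose a chain $\hat\sigma$ missing $\Gamma$ with $\partial\hat\sigma=\partial\sigma$ and $\rho(\hat\sigma)<3\theta_0$. If $\sigma$ is heavy, let $\hat\sigma=\sigma$. Extend this linearly to the $k$-chains of $\cG_j$. For a $(k+1)$-face $\tau$ of $\cG_j$ and a $k$-face $\sigma$ of $\cG_{j+1}$, define
\[
s_j(\tau)=\lk\big(\widehat{\partial\tau},S\big),\qquad
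\gamma_j(\sigma)=\lk\Big(\hat\sigma-\sum_{\sigma'\subset\sigma}\widehat{\sigma'},S\Big),
\]
where $\sigma'$ runs over the $\Lambda^k$ faces of $\cG_j$ that make up $\sigma$. With the restriction map of Appendix~\ref{a:chains},
\[
\delta s_j=0,\qquad s_{j+1}-\res s_j=\delta\gamma_j.
\]
By admissibility and the choice of $\theta_0$, we have $s_j(\tau)=0$ unless $\tau$ has a heavy face. Likewise $\gamma_j(\sigma)=0$ unless $\sigma$ or one of the faces $\sigma'$ is heavy.

Let $\Phi_j$ and $D_j$ be given by Lemma~\ref{l:dual}, and set
\[
S_j=\Phi_js_j,\qquad Y_j=D_js_j-\Phi_{j+1}\gamma_j.
\]
Then $S_j$ is an affine $(m-1)$-cycle, $S_J=0$, and $S_j-S_{j+1}=\partial Y_j$. Both $S_j$ and $Y_j$ have their vertices in $\mathcal L_j$. Each simplex of $S_j$ lies in a ball $B(z,Nr_j)$ with $z\in Z_j$, and each simplex of $Y_j$ lies in a ball $B(z,Nr_{j+1})$ with $z\in Z_j\cup Z_{j+1}$.

To compare $S_0$ with $S$, consider on $\cG_0$ the cochains $s(\tau)=\lk(\partial\tau,S)$ and $\gamma(\sigma)=\lk(\sigma-\hat\sigma,S)$. We have $s-s_0=\delta\gamma$, and $\gamma(\sigma)=0$ unless $\rho(\sigma)>\theta_0$. Hence $\h^m(\spt\Phi_0\gamma)\leq CI_0$, and Lemma~\ref{l:bottom} gives
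\begin{equation}\label{e:SS0}
\Area(S)\leq\Area(S_0)+C\int\rho+C(S)r_0.
\end{equation}

\medskip
\noindent{\it Step 3. Passing to the next finer scale.}
Let $\mathcal K_j$ be the set of affine chains with vertices in $\mathcal L_j$, each of whose simplices lies in a ball $B(z,Rr_j)$ with $z\in Z_j$. Starting from $A_J=0$, we construct $m$-chains $A_j\in\mathcal K_j$ and estimate the errors
\[
W_j=S_j-\partial A_j.
\]

Suppose that $A_{j+1}$ is given. The chain $T_j=A_{j+1}+Y_j$ has boundary $S_j-W_{j+1}$. To each simplex $\Delta$ of $T_j$ we assign a point $z\in Z_j\cup Z_{j+1}$ with $\Delta\subset B(z,Rr_{j+1})$, and a vertex $x$ of $\cG_{j+1}$ with $|x-z|\leq Nr_{j+1}$. Write $T_j=T_j'+T_j''$, where $T_j'$ collects the simplices for which $x$ is good. Since all vertices belong to $\mathcal L_j$, we have $\#T_j''\leq Cb_j$. Therefore the cycle
\[
X_j=S_j-\partial T_j'=W_{j+1}+\partial T_j''
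\]
satisfies
\begin{equation}\label{e:X}
\#X_j\leq\#W_{j+1}+Cb_j.
\end{equation}

Let $\nu$, $\Psi$ and $Q$ be given by Lemma~\ref{l:snap} for the set $Z_j$ and $M=12N\Lambda$. If $Z_j$ is empty, then $S_j=0$, and $T_j'=0$ by \eqref{e:G1}; in that case we take $\Psi=Q=0$. We define
\[
A_j=\Psi T_j'+QS_j.
\]

Let us check that $A_j\in\mathcal K_j$. We have $QS_j\in\mathcal K_j$ because $4N\leq R$. Let $\Delta$ be a simplex of $T_j'$, with its points $z$ and $x$. By \eqref{e:G1}, $\dist(z,Z_j)\leq\kappa r_{j+1}$. So $\nu$ moves the vertices of $\Delta$ by at most $2Rr_{j+1}$, to points of
\[
Z_j\cap B(z,3Rr_{j+1})\subset Z_j\cap B(x,Lr_j).
\]
The new simplex is cut into pieces of diameter at most $6RNr_{j+1}/M=Rr_j/2$. By \eqref{e:G2}, the second application of $\nu$ moves their vertices by at most $\kappa r_j$. Thus the simplices of $\Psi\Delta$ have vertices in $Z_j$ and diameter at most $(R/2+2\kappa)r_j=Rr_j$, as required.

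Since $\partial QS_j=S_j-\Psi S_j$, we have $W_j=\Psi X_j=X_j-\partial QX_j$. It follows that
\begin{equation}\label{e:W}
\#W_j\leq M^{m-1}\#X_j,\qquad W_j=W_{j+1}+\partial U_j,\quad\text{where }U_j=T_j''-QX_j.
\end{equation}
Every simplex of $X_j=S_j-\partial T_j'$ lies in a ball of radius $2Rr_{j+1}$ centred on $Z_j$. By Lemma~\ref{l:snap} and \eqref{e:X}, the chain $U_j$ consists of at most $C(\#W_{j+1}+b_j)$ simplices of diameter at most $Cr_j$. Hence
\begin{equation}\label{e:U}
\h^m(\spt U_j)\leq Cr_j^m(\#W_{j+1}+b_j).
\end{equation}

\medskip
\noindent{\it Step 4. Conclusion.}
We have $M^{m-1}\Lambda^{-m}=(12N)^{m-1}/\Lambda\leq1/2$. So \eqref{e:X} and \eqref{e:W} give
\[
r_j^m\,\#W_j\leq\tfrac12\,r_{j+1}^m\,\#W_{j+1}+Cr_j^mb_j.
\]
As $W_J=0$, summing over $j$ and using \eqref{e:bad} yields $\sum_jr_j^m\,\#W_j\leq C\int\rho$. By \eqref{e:W},
\[
S_0=\partial\Big(A_0+\sum_{j<J}U_j\Big).
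\]
Since $A_0\in\mathcal K_0$, it has at most $C\,\#Z_0$ distinct simplices, whatever their coefficients. With \eqref{e:Z0} and \eqref{e:U} we obtain $\Area(S_0)\leq C\int\rho$. We insert this in \eqref{e:SS0} and let $r_0\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:abl}]
We may assume that $0<\sys_k(\cN)<\infty$. If $z$ misses $\Gamma$ and $u_*[z]\neq0$, the integral of $|\nabla u|^k$ on $z$ is at least $\sys_k(\cN)$. The function $f=\dist(\cdot,\Gamma)^{-k}\mathbf 1_{\{\dist(\cdot,\Gamma)<1\}}$ is integrable on $\R^N$, and its integral on any polyhedral $k$-cycle meeting $\Gamma$ is infinite. So $|\nabla u|^k/\sys_k(\cN)+\eps f$ is admissible for $S_u$ for every $\eps>0$, and Theorem~\ref{t:main} applies.
\end{proof}

\section{Flatness at most scales. Proof of Lemmas~\ref{l:good} and~\ref{l:pairs}}\label{s:flat}

We obtain Lemma~\ref{l:good} by compactness from a description of the gauges $q$ such that
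\begin{equation}\label{e:rigid}
q(\sigma)q(\sigma')=0\qquad\text{for every coplanar pair }(\sigma,\sigma').
\end{equation}
Given such a gauge, call a rational $k$-cell \emph{charged} if $q(\sigma)>0$, and \emph{null} otherwise. A rational $k$-plane is \emph{charged} if it contains a charged cell. Let $E$ be the group generated by the rational $k$-cycles and by the null cells that form a coplanar pair with some charged cell. Note that $q$ vanishes on $E$. Two charged cells are \emph{equivalent} if their sum or their difference belongs to $E$.

\begin{lemma}\label{l:rigid}
Let $q$ be a gauge that satisfies \eqref{e:rigid} and has a charged cell. Then there is an affine $m$-plane $P$, not necessarily rational, such that
\begin{itemize}
\item[(a)] every charged cell meets $P$;
\item[(b)] every rational $k$-plane transverse to $P$ is charged;
\item[(c)] all charged cells are equivalent.
\end{itemize}
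\end{lemma}

\begin{proof}
{\it Step 1. Inside a $k$-plane.}
Cut a rational cell into finitely many rational cells. By \eqref{e:rigid}, at most one piece is charged. The cell is charged exactly when one piece is, and it is then congruent to that piece modulo $E$.

Let $H$ be a charged plane. Two charged cells of $H$ overlap. Their intersection is charged, because the rest of the first can be cut into cells that do not overlap the second. Hence the charged cells of $H$ are equivalent, and by compactness they have a common point $p(H)$. This point is unique, as there are arbitrarily small charged cells. A rational cell of $H$ with $p(H)$ in its relative interior is charged. Every null cell of $H$ belongs to $E$, since it is a piece in a subdivision of a large charged cell.

\medskip
\noindent{\it Step 2. Inside a $(k+1)$-plane.}
Let $\Pi$ be a rational $(k+1)$-plane that contains a charged plane $H_0$. We claim that there is a line $\ell\subset\Pi$ through $p=p(H_0)$ such that
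\begin{equation}\label{e:line}
\text{every rational hyperplane $H$ of $\Pi$ transverse to $\ell$ is charged, and $p(H)\in\ell$.}
\end{equation}

Enumerate the rational hyperplanes of $\Pi$ as $H_0,H_1,\dots$. Cut $\Pi$ into chambers by $H_0,\dots,H_n$ and by the hyperplanes of a rational grid of mesh $O(1/n)$. Join two chambers when they share a charged facet. Each hyperplane of the arrangement contains at most one charged facet. So this graph has no cycle, since a cycle would cross one of these hyperplanes at two different facets. It has no vertex of degree one either, because $q$ vanishes on the boundary of a chamber.

The charged facet in $H_0$ therefore lies on a simple path that is infinite in both directions. This path gives a polygonal curve $\zeta_n$, unbounded at both ends, that meets each hyperplane of the arrangement at most once, and only in a charged facet. If three points occur in order on $\zeta_n$ and converge along a subsequence to $a,b,c$, then $b\in[a,c]$. Otherwise a rational hyperplane would strictly separate $b$ from $[a,c]$, and $\zeta_n$ would meet it twice for some large $n$.

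The point $\zeta_n\cap H_0$ converges to $p$. For $t>0$, let $a_n^\pm(t)$ be the first points at distance $t$ from it on the two halves of $\zeta_n$. Pass to a subsequence with $a_n^+(1)\to p+e$. By the property just proved, $a_n^-(t)\to p-te$, and then $a_n^+(t)\to p+te$, for every $t$. All limit points of the arcs between them lie on $\ell=p+\R e$. A rational hyperplane $H$ transverse to $\ell$ separates $p-te$ from $p+te$ when $t$ is large. For large $n$ the arc then crosses $H$ in a charged facet of diameter $O(1/n)$. This proves \eqref{e:line}.

At most one line satisfies \eqref{e:line}, since two distinct lines are met at different points by some rational hyperplane transverse to both. We denote it by $\ell_\Pi$. As $H_0$ was arbitrary, $p(H)\in\ell_\Pi$ for every charged $H\subset\Pi$.

Next we show that all charged cells in $\Pi$ are equivalent. Let $H,H'\subset\Pi$ be charged. Choose a rational $(k+1)$-simplex $\tau\subset\Pi$ that contains $p(H)$ and $p(H')$ in its interior and is in general position with respect to $\ell_\Pi$. The planes of its facets are transverse to $\ell_\Pi$, hence charged. Exactly two facets $F_1,F_2$ are charged, and the others belong to $E$. With the boundary orientation, $F_1+F_2\in E$.

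Now cut $\tau$ along $H$ and take the boundary of one part. By Step~1,
\[
\pm(H\cap\tau)+\eps_1F_1+\eps_2F_2\in E\qquad\text{with }\eps_1,\eps_2\in\{0,1\}.
\]
Since $H\cap\tau$ is charged, exactly one of $\eps_1,\eps_2$ equals $1$. So $H\cap\tau$ is equivalent to $F_1$, and the same holds for $H'\cap\tau$.

\medskip
\noindent{\it Step 3. Construction of $P$.}
For a rational linear subspace $V$ of dimension $k$, let $\mathcal A_V$ be the set of charged planes parallel to $V$. We view it as a subset of $\Q^N/(V\cap\Q^N)\simeq\Q^m$. Two distinct elements $H,H'$ of $\mathcal A_V$ span a $(k+1)$-plane whose line passes through $p(H)$ and $p(H')$, and is therefore transverse to $V$. By \eqref{e:line}, $\mathcal A_V$ contains the rational line through $H$ and $H'$, and $p$ is affine on it. Thus $\mathcal A_V$, if not empty, is a $\Q$-affine subspace, of dimension $i$ say, and $p$ is $\Q$-affine on it. The real affine span $P_V$ of $p(\mathcal A_V)$ also has dimension $i$.

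Suppose that $i<m$. Choose an affine basis $H_0,\dots,H_i$ of $\mathcal A_V$, and a rational vector $v$ not parallel to the affine span of $H_0\cup\dots\cup H_i$. Let $\Pi_l=H_l+\R v$. Choose a rational hyperplane $V'$ of $V+\R v$ transverse to the directions of all the lines $\ell_{\Pi_l}$. Every rational plane parallel to $V'$ in $\Pi_l$ is charged. As the $\Pi_l$ span a space of dimension $k+i+1$, the dimension of $\mathcal A_{V'}$ is at least $i+1$. Moreover $P_{V'}$ contains the lines $\ell_{\Pi_l}$, hence the points $p(H_l)$, hence $P_V$.

Start from any charged plane $H$ and repeat this operation. We reach a direction $V$ and an $m$-plane $P\ni p(H)$ transverse to it, such that every rational plane parallel to $V$ is charged with its point on $P$. By Step~2, the charged cells of these planes are equivalent to those of $H$.

\medskip
\noindent{\it Step 4. The other directions.}
Let $V'$ be any rational $k$-dimensional direction transverse to $P$. Exchanging rational basis vectors one at a time, we find rational directions $V=V_0,\dots,V_l=V'$, all transverse to $P$, with $\dim(V_i+V_{i+1})=k+1$. Suppose that the conclusion of Step~3 holds for $V_i$. If $\Pi$ is a rational plane parallel to $V_i+V_{i+1}$, then $\ell_\Pi=\Pi\cap P$, and this line is transverse to $V_{i+1}$. By Step~2 the conclusion holds for $V_{i+1}$, and so by induction for $V'$.

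This proves (b), and shows that the point of a plane transverse to $P$ lies on $P$. Two distinct $m$-planes are met at different points by some rational $k$-plane transverse to both. Hence $P$ does not depend on the initial plane $H$, and (a) and (c) follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:good}]
Enumerate all coplanar pairs. If the lemma fails, there are gauges $q_n$ such that
\begin{equation}\label{e:contra}
\big|\{\theta\in[\theta_0,2\theta_0]\colon(q_n,\theta)\text{ is not good}\}\big|>n\xi_n,
\end{equation}
where $\xi_n$ is the sum of $q_n(\sigma)q_n(\sigma')$ over the first $n$ pairs. In particular $\xi_n\to0$. There are countably many rational chains, so a subsequence converges pointwise to a gauge $q$, which satisfies \eqref{e:rigid}.

Consider the finitely many $k$-faces of the grids $\Z^N$ and $\Lambda\Z^N$ with centre in $B(0,L+\kappa\Lambda)$. For large $n$, those that are null for $q$ satisfy $q_n<\theta_0$. If all of them are null, then \eqref{e:G1} and \eqref{e:G2} hold vacuously for every $\theta\geq\theta_0$, contrary to \eqref{e:contra}.

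Otherwise, fix a charged face $\sigma_0$ among them and apply Lemma~\ref{l:rigid}. If a null cell $\sigma'$ forms a coplanar pair with a charged cell $\sigma$, then $q_n(\sigma')\leq2\xi_n/q(\sigma)$ for large $n$. Hence $q_n(c)=O(\xi_n)$ for every fixed $c\in E$. By (c), each of our charged faces satisfies
\[
|q_n(\sigma)-q_n(\sigma_0)|=O(\xi_n).
\]
For $\theta$ outside an interval of length $O(\xi_n)$, the inequality $q_n(\sigma)>\theta$ therefore holds either for none of our faces, or exactly for the charged ones. In the first case $(q_n,\theta)$ is good.

In the second case, the points of $Z\cap B(0,L)$ are within distance $N$ of $P$ by (a), and so is their convex hull. The points of $Z'\cap B(0,L)$ are within distance $N\Lambda$ of $P$. To obtain \eqref{e:G1} and \eqref{e:G2}, it suffices to show that every $p\in P$ is within distance $N^2$ of the centre of a charged face of $\Z^N$.

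Choose a coordinate $m$-plane onto which $P$ projects with the largest Jacobian. Then $P$ is a graph over it, with partial derivatives at most $1$ in absolute value. Rounding these $m$ coordinates of $p$ to integers, we find $p'\in P$ with $|p'-p|_\infty\leq m/2$ that lies in a $k$-plane of the grid transverse to $P$. By (b), a large cube of this plane is charged, hence so is one of its unit faces. By (a) this face contains $p'$.

So $(q_n,\theta)$ is good outside a set of measure $O(\xi_n)$, which contradicts \eqref{e:contra}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:pairs}]
Here the constants may depend on $\sigma$ and $\sigma'$. After a translation, we apply Fubini's theorem along the planes parallel to $\sigma$. This reduces the lemma to the case where $\sigma,\sigma'\subset\R^k$ and $\rho\in L^1(\R^k)$. We may replace the cells by their interiors.

For a finite set $X\subset\R^k$, let $O_j(X)$ be the set of $x$ such that both $x+r_j\sigma$ and $x+r_j\sigma'$ meet $X$. We claim that
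\begin{equation}\label{e:tree}
\sum_jr_j^{-k}|O_j(X)|\leq C\,\#X.
\end{equation}
Take a spanning tree on $X$ of minimal length. By minimality, the edges of the tree path between $a,b\in X$ have length at most $|a-b|$. So, if $x\in O_j(X)$, some edge of length $t\leq Cr_j$ meets $x+r_j\partial\sigma$. For a given edge, this happens on a set of $x$ of measure at most $Ctr_j^{k-1}$. The sum of $t/r_j$ over the scales $r_j\geq t/C$ is bounded, and there are at most $\#X$ edges. This proves \eqref{e:tree}.

Now let $X$ be a Poisson point process with intensity $\rho\,dx$, so that $\#X$ has mean $\int\rho$. The two cells are disjoint, hence $x\in O_j(X)$ with probability
\[
\big(1-e^{-\rho(x+r_j\sigma)}\big)\big(1-e^{-\rho(x+r_j\sigma')}\big).
\]
Since $1-e^{-t}\geq(t\wedge1)/2$, the lemma follows by taking expectations in \eqref{e:tree}.
\end{proof}

\section{The lattice case. Proof of Theorem~\ref{t:lattice}}\label{s:lattice}

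We may assume that $\sum w(\sigma)<\infty$. For a $k$-face $\sigma$, let $\sigma^*$ be the dual $m$-face, oriented so that the intersection number $\sigma\cdot\sigma^*$ is $1$. Let $S$ be the boundary of $\sum\omega(\sigma)\sigma^*$, barycentrically subdivided.

If $z$ is a polyhedral $k$-cycle in general position, then $\tilde z=\sum(z\cdot\sigma^*)\sigma$ is a cycle of the grid, and $\lk(z,S)=\omega(\tilde z)$. So Lemma~\ref{l:spread} applies with the weight $w(\sigma)$ on $\sigma^*$, and gives $\Mod(S)\leq\sum w(\sigma)$. By Theorem~\ref{t:main}, for every $\eps>0$ there is a filling $A$ of $S$ with
\[
\h^m(\spt A)\leq C\sum w(\sigma)+\eps.
\]

For $y\in(-1/2,1/2)^N$, the $k$-skeleton translated by $y$ misses $\spt S$. For almost every such $y$, the translated $(k-1)$-skeleton misses $\spt A$. Then $\beta_y(\sigma)=(\sigma+y)\cdot A$ is a well-defined cochain, and for every cycle $z$ of the grid,
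\[
\beta_y(z)=\lk(z+y,S)=\lk(z,S)=\omega(z).
\]
By the area formula for the coordinate projections, the mean number of faces $\sigma$ such that $\sigma+y$ meets $\spt A$ is at most $\binom Nk\h^m(\spt A)$. This proves \eqref{e:lattice}.

For the second statement, we may assume that $\Cut(\omega)>0$. Enumerate the cycles with $\omega(z)\neq0$ as $z_1,z_2,\dots$, and let $v_n$ be the largest value of $\sum t_i$ among the packings that use $z_1,\dots,z_n$. By linear programming duality there are weights $w_n$ with sum $v_n$ such that $w_n(z_i)\geq1$ for $i\leq n$. Since the cycles are integral, we may take $w_n\leq1$. A pointwise subsequential limit $w$ satisfies all the constraints, and $\sum w(\sigma)\leq\lim v_n$. By \eqref{e:lattice}, $\Cut(\omega)\leq2C_Nv_n$ for large $n$.\qed

\section{Liftings in $BV$. Proof of Theorem~\ref{t:lift}}\label{s:lift}

For a map $u$ from a finite box $V\subset\Z^N$ to a metric space, let $\mathcal V(u)$ be the sum of $\dist(u(x),u(x'))$ over the edges $xx'$ of $V$.

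\begin{lemma}\label{l:discrete}
If $G$ has prime order, every $u\colon V\to\cN/G$ has a lifting $n\colon V\to\cN$ with $\mathcal V(n)\leq C|G|\,\mathcal V(u)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:lift}]
A nontrivial finite solvable group has a normal subgroup $G'$ of prime index, and $G/G'$ acts by isometries on $\cN/G'$ with quotient $\cN/G$. By induction we may assume that $G$ has prime order.

Divide $\Omega$ into cubes $x+(0,h)^N$, where $1/h$ is an integer. For $y\in(0,h)^N$, let $u_h$ take the value $u(x+y)$ on $x+(0,h)^N$. We also regard $u_h$ as a map on a box of $\Z^N$. The mean over $y$ of $h^{N-1}\mathcal V(u_h)$ is at most $|u|_{BV}$. Changing one coordinate at a time, we see that the mean of $\int_\Omega\dist(u_h,u)$ is at most $h|u|_{BV}$. Choose $y$ so that both quantities are at most three times these bounds. Lemma~\ref{l:discrete} gives piecewise constant liftings $n_h$ of $u_h$ with
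\[
|n_h|_{BV}\leq h^{N-1}\mathcal V(n_h)\leq C|G|\,|u|_{BV}.
\]

Let $(a_i)$ be dense in $\cN$. The real functions $\dist(n_h,a_i)\wedge1$ are bounded in $BV(\Omega)$. Along a sequence $h\to0$ they all converge almost everywhere, and $u_h\to u$ almost everywhere. At a point $x$ of convergence, $n_h(x)$ approaches the finite orbit $u(x)$. It has only one limit point, since the truncated distances to the $a_i$ separate points. So $n_h$ converges almost everywhere to a lifting $n$ of $u$, and the estimate passes to the limit by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:discrete}]
Let $\lambda(x)$ be the diameter of the orbit $u(x)$, and let $b$ be the number of edges of $\Z^N$ that leave $V$. It suffices to prove the estimate with the additional term $Cb\max\lambda$. Indeed, we may apply this weaker estimate to the box made of $s^N$ disjoint reflected copies of $V$, with $u$ extended by reflection. On one of the copies the desired estimate then holds up to $O(1/s)$. As $u$ has finitely many liftings, we conclude by letting $s\to\infty$.

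For an edge $e=xx'$ of $V$, set $\ell(e)=\dist(u(x),u(x'))$. Then, for any lifting $n$,
\begin{equation}\label{e:orbit}
|\lambda(x)-\lambda(x')|\leq2\ell(e),\qquad\dist(n(x),n(x'))\leq\ell(e)+\lambda(x).
\end{equation}
Every nonzero element generates $G$, so distinct points of the orbit $u(x)$ are at distance at least $\lambda(x)/|G|$.

For $t\in[0,1)$ and $i\in\Z$, let $V_i=\{2^{i+t}\leq\lambda<2^{i+1+t}\}$. Call an edge of $V$ \emph{separated} if it is contained in no $V_i$. If $\lambda(x)\geq\lambda(x')$ and $\lambda(x)>0$, the edge $xx'$ is separated for a set of $t$ of measure at most $2(\lambda(x)-\lambda(x'))/\lambda(x)$. We may thus fix $t$ with
\begin{equation}\label{e:sep}
\sum_{xx'\text{ separated}}\max\big(\lambda(x),\lambda(x')\big)\leq4\mathcal V(u).
\end{equation}

Take any lifting $n_0$ and fix $i$. For an oriented edge $e=xx'$ of $V_i$, choose $\omega(e)\in G$, odd under reversal of $e$, such that $\dist(n_0(x),\omega(e)n_0(x'))=\ell(e)$. On these edges let $w_i(e)=2^{-i}|G|\ell(e)$. On the other edges of $\Z^N$ let $\omega=0$, with $w_i=1$ if exactly one end is in $V_i$ and $w_i=0$ otherwise.

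Consider a simple loop $z$ with $\omega(z)\neq0$. It meets $V_i$, and if it leaves $V_i$ then $w_i(z)\geq1$. If it stays in $V_i$, then following $\omega$ along $z$ gives a sequence of points of $\cN$, with steps of length $\ell(e)$, that joins two distinct points of one orbit. So again $w_i(z)\geq1$. Every integral $1$-cycle is a sum of simple loops without cancellation, so Theorem~\ref{t:lattice} applies.

We obtain $f\colon\Z^N\to G$ such that $\omega(xx')=f(x')-f(x)$ on all but $C\sum_ew_i(e)$ edges. Set $n=fn_0$ on $V_i$. Do this for every $i$, and keep $n=n_0$ where $\lambda=0$. On the edges of $V_i$ that are not exceptional, $\dist(n(x),n(x'))=\ell(e)$. By \eqref{e:orbit} and \eqref{e:sep},
\[
\mathcal V(n)\leq5\mathcal V(u)+C\sum_i2^i\sum_ew_i(e)\leq C|G|\,\mathcal V(u)+Cb\max\lambda.\qedhere
\]
\end{proof}

\appendix

\section{Three operations on chains}\label{a:chains}

Let $\cG$ be a cubical grid. Each face $\sigma$ has a dual face $\sigma^*$ of complementary dimension. The vertices of the barycentric subdivision of $\sigma^*$ are the centres of the faces that contain $\sigma$. With suitable orientations, $f\mapsto\sum f(\sigma)\sigma^*$ followed by this subdivision defines a map $\Phi$ from finitely supported $(N-i)$-cochains to affine $i$-chains. It satisfies $\partial\Phi=\Phi\delta$ and sends the indicator of an $N$-cube to its centre.

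For the grids of Section~\ref{s:fill} we denote these maps by $\Phi_j$. If $f$ is a cochain on $\cG_j$, the value of $\res f$ on a face of $\cG_{j+1}$ is the sum of $f$ over the faces of the same dimension that subdivide it. The map $\res$ commutes with $\delta$.

\begin{lemma}\label{l:dual}
There is an operator $D_j$ with $\Phi_j-\Phi_{j+1}\res=\partial D_j+D_j\delta$. For a cochain supported on one face $\sigma$, the vertices of its image under $D_j$ belong to $\mathcal L_j$ and lie in the $N$-cubes of $\cG_{j+1}$ that contain $\sigma$.
\end{lemma}

\begin{proof}
Assign to $\sigma$ the complex of all affine simplices with such vertices. This complex is acyclic, and it decreases when $\sigma$ is replaced by a face that contains it. It carries both chain maps, and both send the indicator of an $N$-cube to a point. The acyclic carrier theorem gives $D_j$ over $\Z$, and we tensor with $G$.
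\end{proof}

\begin{lemma}\label{l:snap}
Let $M\geq1$ be an integer, $Z\subset\R^N$ a finite nonempty set and $\nu\colon\R^N\to Z$ a nearest point map. There are a chain map $\Psi$ and an operator $Q$ on affine chains, with $\mathrm{id}-\Psi=\partial Q+Q\partial$, such that for every simplex $\Delta$ of dimension $i\leq N$:
\begin{itemize}
\item[(i)] $\Psi\Delta$ is obtained by applying $\nu$ to the vertices of $\Delta$, cutting the resulting simplex $\Delta'$ into $M^i$ simplices of diameter at most $(N/M)\diam\Delta'$, and applying $\nu$ to their vertices;
\item[(ii)] $Q\Delta$ has at most $C(M,N)$ simplices, and their vertices are points of $Z$ or vertices of $\Delta$; if $\Delta\subset B(z,t)$ with $z\in Z$, these simplices lie in $B(z,4t)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the edgewise subdivision \cite{EG}. Parametrize $[v_0,\dots,v_i]$ by $v_0+\sum t_l(v_l-v_{l-1})$, with $1\geq t_1\geq\dots\geq t_i\geq0$. Cut along the hyperplanes where some $t_l$ or $t_l-t_{l'}$ belongs to $\frac1M\Z$. This gives $M^i$ simplices with the diameter required in (i). We order their vertices by increasing coordinates and give them the signs of their orientations. The result is a chain map $\Sd$ that commutes with affine maps. The cone construction on the standard simplices gives an operator $Q_1$, which also commutes with affine maps, with $\mathrm{id}-\Sd=\partial Q_1+Q_1\partial$.

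Let $\nu_\#$ apply $\nu$ to the vertices, and let $Q_0$ be the prism operator with $\mathrm{id}-\nu_\#=\partial Q_0+Q_0\partial$. Since $\nu\circ\nu=\nu$, we may take $\Psi=\nu_\#\Sd\nu_\#$ and $Q=Q_0+\nu_\#Q_1\nu_\#$. The last assertion holds because $\nu$ maps $B(z,t)$ into $B(z,2t)$ for $z\in Z$.
\end{proof}

The last lemma is a case of the deformation theorem of Federer and Fleming \cite{FF}.

\begin{lemma}\label{l:bottom}
Let $\cG$ have vertices $y+r\Z^N$, and set $s(\tau)=\lk(\partial\tau,S)$ on its $(k+1)$-faces. For almost every $y$,
\[
\Area(S)\leq\Area(\Phi s)+a(y),
\]
where $a\geq0$ is $r\Z^N$-periodic and has mean at most $C(S)r$.
\end{lemma}

\begin{proof}
Let $t(x)$ be the $\ell^\infty$-distance from $x$ to the $k$-skeleton. For almost every $y$ it is positive on $\spt S$. In coordinates centred at a vertex nearest to $x$, it is the $m$-th smallest of the numbers $|x_i|\leq r/2$. In these coordinates, set
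\[
\varphi_i(x)=\frac r2\max\Big(-1,\ \frac{x_i}{t(x)}\wedge1\Big).
\]
This defines a locally Lipschitz map from $\{t>0\}$ to the dual $(m-1)$-skeleton, with $|\varphi(x)-x|\leq Cr$ and $|\nabla\varphi|\leq Cr/t$. The segment from $x$ to $\varphi(x)$ stays in $\{t>0\}$.

On each simplex of $S$, the Jacobian of the linear homotopy is at most $C(S)r(r/t)^{m-1}$. Let $a(y)$ be the sum of the integrals of this bound over the simplices. For fixed $x$, the probability over $y$ that $t(x)<\eps r$ is at most $C\eps^m$. Hence $a$ has mean at most $C(S)r$.

The cycle $\varphi_\#S$ is homologous to a cellular cycle $\Phi s'$ inside the dual $(m-1)$-skeleton, which is $\h^m$-negligible. All these operations avoid the $k$-skeleton, so they preserve the linking numbers with the cycles $\partial\tau$. Therefore $s'=\pm s$, with a sign fixed by the orientation conventions, and the lemma follows.
\end{proof}

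\end{document}
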